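# The Kato square root problem on arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kato square root estimate for $\partial_t-\operatorname{div}A(x,t)\nabla+V$ with Dirichlet conditions on $\Omega\times\mathbb R$. The open set $\Omega\subset\mathbb R^n$ and the potential $0\le V\in L^1_{\rm loc}(\Omega)$ are arbitrary, and $A$ is complex and merely measurable. The constants depend only on dimension and ellipticity. The elliptic estimate follows, as does a result on mixed boundary conditions with an arbitrary closed Dirichlet part. In contrast, the square root property fails for Neumann conditions on a bounded domain in $\mathbb R^3$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and $0\le V\in L^1_{\rm loc}(\Omega)$. Let $A:\Omega\times\mathbb R\to\mathbb C^{n\times n}$ and $a:\Omega\times\mathbb R\to\mathbb C$ be measurable, with
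$$|A|,|a|\le\Lambda,\qquad \operatorname{Re}A\xi\cdot\bar\xi\ge\Lambda^{-1}|\xi|^2,\qquad \operatorname{Re}a\ge\Lambda^{-1}.\tag{1.1}$$
We write $\|\cdot\|$ for $L^2$ norms and $\nabla=\nabla_x$. The operators $D_t^{1/2}$ and $H_t$ have symbols $|\tau|^{1/2}$ and $i\operatorname{sgn}\tau$. Given a form domain $\mathsf F\subset H^1(\Omega)$, put
$$\mathsf E(\mathsf F)=L^2(\mathbb R;\mathsf F)\cap H^{1/2}(\mathbb R;L^2(\Omega)).$$
On this space the form
$$\mathfrak h(u,v)=\iint H_tD_t^{1/2}u\,\overline{D_t^{1/2}v}+A\nabla u\cdot\overline{\nabla v}+aVu\bar v$$
defines a maximal accretive operator $\mathcal H=\partial_t-\operatorname{div}A\nabla+aV$ in $L^2(\Omega\times\mathbb R)$. If $A$ and $a$ do not depend on $t$, then $L=-\operatorname{div}A\nabla+aV$ denotes the operator in $L^2(\Omega)$ with form domain $\mathsf F$.

### Results

**Theorem A.** *Let $\Omega$ be any open set and $\mathsf F=H^1_0(\Omega)\cap L^2(\Omega,V\,dx)$. Then $\operatorname{dom}\sqrt{\mathcal H}=\mathsf E(\mathsf F)$ and*
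$$\|\sqrt{\mathcal H}\,u\|\approx\|\nabla u\|+\|D_t^{1/2}u\|+\|V^{1/2}u\|,$$
*with constants depending only on $n$ and $\Lambda$.*

**Corollary B.** *If moreover $A$ and $a$ are independent of $t$, then $\operatorname{dom}\sqrt L=\mathsf F$ and $\|\sqrt L\,u\|\approx\|\nabla u\|+\|V^{1/2}u\|$, with constants depending only on $n$ and $\Lambda$.*

**Theorem C.** *Let $V=0$ and let $\Gamma\subset\partial\Omega$ be closed. Suppose that $N=\overline{\partial\Omega\setminus\Gamma}$ is compact and that, near each point of $N$, $\Omega$ is the region above a Lipschitz graph in some orthonormal coordinates. Let $\mathsf F$ be the closure of $C_c^\infty(\mathbb R^n\setminus\Gamma)|_\Omega$ in $H^1(\Omega)$. Then $\operatorname{dom}\sqrt{\mathcal H}=\mathsf E(\mathsf F)$ with equivalent norms. For time-independent $A$, also $\operatorname{dom}\sqrt L=\mathsf F$.*

Some hypothesis on the Neumann part is necessary.

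**Theorem D.** *There are a bounded connected open set $\Omega\subset\mathbb R^3$ and $\beta\in L^\infty(\Omega;\mathbb R)$ such that $L=-\operatorname{div}(1+i\beta)\nabla$, with form domain $H^1(\Omega)$, satisfies $H^1(\Omega)\not\subset\operatorname{dom}\sqrt L$.*

### Previous results

The elliptic problem goes back to Kato [Ka] and Lions [Li]. It was solved on $\mathbb R^n$ in [AHLMT], on Lipschitz domains in [AT], and for mixed conditions in [AKM, EHT]. The best established result is due to Bechtel, Egert and Haller-Dintelmann [BEH]; see also [BHSTW]. It requires the Dirichlet part to be Ahlfors–David regular, even for pure Dirichlet conditions. It also covers systems and locally uniform Neumann parts, which we do not treat. Potentials in $L^p+L^\infty$ are handled in [GHN], and a class containing the reverse Hölder class $RH_2$ in [Ba].

The statement of Corollary B was announced in a 2019 preprint of Bailey and Ouhabaz [BO]. Their argument assumes regularity of order $\alpha>1$ for $-\Delta+V$ and needs constants that remain bounded as $\alpha\downarrow1$. To our knowledge that preprint was withdrawn, and the later papers [BEH, BHSTW] present the Ahlfors–David regular case as the best known. We take from [BO] only the idea of replacing open sets by large potentials. Theorems A, C and D are not claimed there.

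For coefficients measurable in time, the parabolic problem on $\mathbb R^{n+1}$ was solved by Auscher, Egert and Nyström [AEN]. Weighted and kinetic versions appear in [AtEN, Ny]. On cylinders, Ouhabaz [Ou] assumes both regularity in time and the elliptic square root property. The problem on cylinders without regularity of the coefficients is raised in [BHSTW].

### Method

We use the key mechanism of [AEN]: the hidden coercivity of parabolic operators, which originates with Kaplan [Kap], and its self-improvement in mixed Lebesgue norms. In [AEN] the extra integrability produces decay in time. Here it produces a power of capacity (Lemma 8).

This reduces Theorem A to a weighted $L^2$ inequality. A $T(b)$ argument, in the spirit of [AHLMT], shows that the weight has local capacities dominated by those of $V$. The required inequality then follows from positivity and the spectral theorem for the self-adjoint operator $|D_t|-\Delta$.

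## 2. Preliminaries

Throughout, $\lambda$ ranges over $2^{\mathbb Z}$. Put
$$\mathcal E(u)=\|\nabla u\|^2+\|D_t^{1/2}u\|^2,\qquad \mathcal E_V(u)=\mathcal E(u)+\|V^{1/2}u\|^2,$$
$$\|u\|_{(\lambda)}^2=\|u\|^2+\lambda^2\mathcal E(u),\qquad \|u\|_{(\lambda,V)}^2=\|u\|^2+\lambda^2\mathcal E_V(u).$$
The operator $H_t$ is a skew-adjoint isometry commuting with $\nabla$ and $V^{1/2}$. With $\delta=(2\Lambda^2)^{-1}$ this gives the hidden coercivity
$$\operatorname{Re}\mathfrak h(u,(1+\delta H_t)u)\ge\delta\,\mathcal E_V(u).\tag{2.1}$$
By the Lax–Milgram lemma, $1+\lambda^2\mathcal H:\mathsf E(\mathsf F)\to\mathsf E(\mathsf F)^*$ is invertible and
$$\|(1+\lambda^2\mathcal H)^{-1}\Psi\|_{(\lambda,V)}\lesssim\sup\{|\langle\Psi,v\rangle|:\|v\|_{(\lambda,V)}\le1\}.\tag{2.2}$$
In particular the part of $\mathcal H$ in $L^2$ is maximal accretive. After reversing time, its adjoint is of the same type.

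For a maximal accretive operator $T$ define
$$S_T(f)=\sum_\lambda\lambda^{-2}\|f-(1+\lambda^2T)^{-1}f\|^2 .$$
We use three published results.

**(Q1)** ([Mc2], [Ha, Chapters 6–7].) One has $f\in\operatorname{dom}\sqrt T$ if and only if $S_T(f)<\infty$. In that case $S_T(f)\approx\|\sqrt Tf\|^2$ with absolute constants. (The usual integral in $d\lambda/\lambda$ is comparable to the sum by the resolvent identity.)

**(Q2)** ([AEN, Theorem 2.6].) Theorem A holds for $\mathcal H_0=\partial_t-\operatorname{div}A\nabla$ on $\mathbb R^{n+1}$. Thus $S_{\mathcal H_0}(f)\lesssim\mathcal E(f)$.

**(Q3)** ([AEN, Lemma 2.10 and §6.1].) For $p>2$ close enough to $2$, depending on $n$ and $\Lambda$, and for $g_0,F\in L^2\cap L^2_tL^p_x$, the function $z=(1+\mathcal H_0)^{-1}(g_0+\operatorname{div}F)$ satisfies
$$\big\||z|+|\nabla z|+|D_t^{1/2}z|\big\|_{L^2_tL^p_x}\lesssim\big\||g_0|+|F|\big\|_{L^2_tL^p_x}.$$

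Fix such a $p\le8/3$ with $H^1(\mathbb R^n)\subset L^p$. Any $g\in L^2$ equals $g_0-\operatorname{div}\nabla g_0$ with $g_0=(1-\Delta)^{-1}g$. Hence
$$\big\||z|+|\nabla z|+|D_t^{1/2}z|\big\|_{L^2_tL^p_x}\lesssim\|g\|\quad\text{for }z=(1+\mathcal H_0)^{-1}g.\tag{2.3}$$

**Lemma 1.** *Suppose that $S_{\mathcal H}(f)\lesssim\mathcal E_V(f)$ on a dense subspace of $\mathsf E(\mathsf F)$, for all coefficients satisfying (1.1). Then the conclusions of Theorem A and Corollary B hold for $\mathsf F$. If $\|f\|^2$ is added to the right side of the hypothesis, the same domain identities hold with equivalent inhomogeneous norms.*

*Proof.* By (Q1) and closedness, $\sqrt{\mathcal H}$ and $\sqrt{\mathcal H^*}$ are defined on $\mathsf E(\mathsf F)$ and satisfy the upper bound there. For $u\in\operatorname{dom}\mathcal H$, (2.1) gives
$$\delta\,\mathcal E_V(u)\le\|\sqrt{\mathcal H}u\|\,\|\sqrt{\mathcal H^*}(1+\delta H_t)u\|\lesssim\|\sqrt{\mathcal H}u\|\,\mathcal E_V(u)^{1/2}.$$
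Since $\operatorname{dom}\mathcal H$ is a core for $\sqrt{\mathcal H}$, the parabolic assertion follows.

For time-independent coefficients, apply the upper bound to $f(x)\eta(t)$, where $\hat\eta=1_{(0,\theta)}$. Plancherel's theorem gives
$$\frac1\theta\int_0^\theta S_{i\tau+L}(f)\,d\tau\lesssim\|\nabla f\|^2+\|V^{1/2}f\|^2+\theta\|f\|^2 .$$
Let $\theta\to0$, use Fatou's lemma, and repeat the duality argument without $H_t$. The inhomogeneous case is identical. ∎

**Convention for Sections 3–5.** We take $\Omega=\mathbb R^n$ and $V$ bounded, and write $\mathsf E=\mathsf E(H^1(\mathbb R^n))$. Constants never depend on $V$. All statements are invariant under dyadic parabolic dilations, with potentials rescaled accordingly. We may therefore normalize a given scale to $1$.

## 3. Local capacities

For a dyadic cube $Q\subset\mathbb R^n$ of side $\ell=\ell(Q)$ define
$$k(Q)=\frac1{|Q|}\min_{\phi\in H^1(\mathbb R^n;\mathbb R)}\int\phi^2+\ell^2|\nabla\phi|^2+\ell^21_{3Q}V(1-\phi)^2 .$$
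By truncation, the minimizer $\phi_Q$ takes values in $[0,1]$. Let $\chi_Q$ be a standard smooth cutoff, equal to $1$ on $3Q$ and supported in $5Q$. Using it as a competitor shows $k(Q)\lesssim1$.

Write $Q^{(j)}$ for the $j$th dyadic ancestor of $Q$, and set
$$\kappa(Q)=\sum_{j\ge0}3^{-j}k(Q^{(j)}),\qquad \kappa_\lambda=\sum_{\ell(Q)=\lambda}\kappa(Q)1_Q,\qquad W=\sum_\lambda\lambda^{-2}\kappa_\lambda^2 .$$
If $Q,Q'$ have side $\lambda$ and their centres are at sup-distance $d\lambda$, then
$$\kappa(Q)\lesssim1,\qquad\kappa(Q^{(j)})\le3^j\kappa(Q),\qquad\kappa(Q')\lesssim(1+d)^{n+2}\kappa(Q).\tag{3.1}$$
For the last bound take the least $j$ with $2^j\ge1+d$. Then $3Q'^{(i)}\subset3Q^{(i+j)}$, and hence $k(Q'^{(i)})\le2^{jn}k(Q^{(i+j)})$, for all $i\ge0$.

Let $B$ be either $-\Delta$ on $\mathbb R^n$ or $|D_t|-\Delta$ on $\mathbb R^{n+1}$. In the second case the form of $B$ is $\mathcal E$, and the kernel of $e^{-sB}$ is the Gauss kernel in $x$ times the Poisson kernel in $t$. For a bounded function $\sigma\ge0$ put
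$$P^\sigma_\lambda=e^{-\lambda^2(B+\sigma)},\qquad J^\sigma_\lambda=(1+\lambda^2(B+\sigma))^{-1},\qquad D^\sigma_\lambda=J^0_\lambda-J^\sigma_\lambda=\lambda^2J^0_\lambda\,\sigma J^\sigma_\lambda .$$
By Trotter's formula these operators preserve positivity. For $g\ge0$, the functions $P_\lambda^\sigma g$ and $J_\lambda^\sigma g$ decrease as $\sigma$ increases. Completing the square gives
$$(D^\sigma_1g,g)=\min_u\Big(\|(1+B)^{1/2}(z-u)\|^2+\int\sigma|u|^2\Big),\qquad z=J^0_1g.\tag{3.2}$$

**Lemma 2 (Hardy inequality).** *For $f\in H^1(\mathbb R^n)$,*
$$\int W|f|^2\lesssim\int|\nabla f|^2+V|f|^2.$$

*Proof.* We may assume $f\ge0$. Young's convolution inequality in the scale variable gives $W\le9\sum_Q\ell(Q)^{-2}k(Q)^21_Q$.

Take $B=-\Delta$. We claim that
$$(D^V_\lambda1_Q,1_Q)\gtrsim k(Q)|Q|\quad\text{if }\ell(Q)=\lambda.\tag{3.3}$$
Let $\lambda=1$. The function $z=(1-\Delta)^{-1}1_Q$ is Lipschitz and bounded below on $5Q$, with dimensional constants. Let $u$ be the minimizer in (3.2) and put $\phi=\chi_Q(z-u)/z$. Then $\|\phi\|_{H^1}\lesssim\|z-u\|_{H^1}$, and $1-\phi=u/z$ on $3Q$. This proves (3.3).

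Let $f_\lambda$ be the convolution of $f$ with the probability density $c_n\lambda^{-n}e^{-|x|/\lambda}$. On $Q$ it is comparable to $m_Q=\inf_Qf_\lambda$. Positivity and (3.3) give $\int_QD^V_\lambda f_\lambda\gtrsim m_Qk(Q)|Q|$. Therefore
$$\sum_{\ell(Q)=\lambda}k(Q)^2\int_Qf^2\lesssim\|D^V_\lambda f_\lambda\|^2+\|f-f_\lambda\|^2\lesssim\|f-J^0_\lambda f\|^2+\|f-J^V_\lambda f\|^2+\|f-f_\lambda\|^2 .$$
Multiply by $\lambda^{-2}$ and sum, using the spectral theorem and Plancherel's theorem. ∎

Call $Q$ **thin** if $k(Q)\le\delta_0$. The constant $\delta_0=\delta_0(n)>0$ is fixed in the next proof.

**Lemma 3 (packing).** *For $0<\varepsilon\le1$ and every dyadic cube $Q_0$,*
$$\sum_{R\subset Q_0,\ R\text{ thin}}\kappa(R)^\varepsilon|R|\lesssim_\varepsilon|Q_0|.$$

*Proof.* Let $Q$ be thin and $\phi=\phi_Q$. Call a dyadic cube $R\subset Q$ *bad* if $\phi>1/2$ on more than half of $5R$. We have $|\{\phi>1/2\}|\le4\delta_0|Q|$. By the weak type bound for the maximal function, we can fix $\delta_0$ so that the union of the bad cubes has measure at most $|Q|/2$.

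Call $R\subset Q$ *good* if it lies in no bad cube. For good $R$, the function $\psi=(2\phi-1)_+$ vanishes on half of $5R$. Also $0\le1-\psi\le2(1-\phi)$. Using $\chi_R\psi$ as a competitor, together with Poincaré's inequality, we get
$$k(R)|R|\lesssim\ell(R)^2\int_{5R}|\nabla\phi|^2+1_{3Q}V(1-\phi)^2 .$$
Let $\mathcal G_j$ be the family of good cubes of side $2^{-j}\ell(Q)$. Then $\sum_{\mathcal G_j}k(R)|R|\lesssim4^{-j}|Q|$. Ancestors within $Q$ of good cubes are good, so
$$\sum_{\mathcal G_j}\kappa(R)|R|\lesssim\Big(\sum_{i<j}3^{-i}4^{i-j}+3^{-j}\Big)|Q|\lesssim3^{-j}|Q|.$$
By Hölder's inequality, $\sum_j\sum_{\mathcal G_j}\kappa(R)^\varepsilon|R|\lesssim_\varepsilon|Q|$.

Apply this to the maximal thin cubes in $Q_0$, then to the maximal thin cubes inside their bad cubes, and so on. The total measure at least halves at each step, and every thin cube is good at some step. ∎

Let $\mathcal K_\lambda$ be the family of parabolic cubes $K=Q\times I$, where $Q$ is dyadic of side $\lambda$ and $I$ is a dyadic interval of length $\lambda^2$. Put $\ell(K)=\lambda$ and $\kappa(K)=\kappa(Q)$, and call $K$ thin if $Q$ is. Write $X_K=(x_K,t_K)$ for its centre and $f_K$ for the mean of $f$ over $K$. Set $\chi_K=\chi_Q\otimes\chi_I$ and
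$$\rho_K(x,t)=\exp\Big(-\big(1+\lambda^{-2}|x-x_K|^2+\lambda^{-4}|t-t_K|^2\big)^{1/2}\Big).$$
Interpolation between $L^2$ and $H^1$ in $t$ gives
$$\|\eta u\|_{(\lambda)}\lesssim\big(\|\eta\|_\infty+\lambda\|\nabla\eta\|_\infty+\lambda^2\|\partial_t\eta\|_\infty\big)\|u\|_{(\lambda)}.\tag{3.4}$$

**Lemma 4 (oscillation).** *For $0<\varepsilon\le1$, $c>0$ and $f\in\mathsf E$,*
$$\sum_{K\text{ thin}}\frac{\kappa(K)^\varepsilon}{\ell(K)^2}\iint\rho_K^c|f-f_K|^2\lesssim_{\varepsilon,c}\mathcal E(f).$$

*Proof.* For $K=Q\times I\in\mathcal K_\lambda$ we have $\rho_K^c\le e^{-c|x-x_K|/2\lambda}e^{-c|t-t_K|/2\lambda^2}$. Let $f_Q(t)$ be the mean of $f(\cdot,t)$ over $Q$, and split $f-f_K=(f-f_Q)+(f_Q-f_K)$.

Fix $r\in(1,2)$ with $r\ge2n/(n+2)$, and let $M$ be the maximal operator in $x$. The Sobolev–Poincaré inequality on the cubes $2^jQ$ gives, for almost every $t$,
$$\lambda^{-2}\int e^{-c|x-x_K|/2\lambda}|f-f_Q|^2\,dx\lesssim|Q|\inf_Q(M|\nabla f|^r)^{2/r}.$$
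The time weights have bounded sum over $I$. By Lemma 3 and Carleson's lemma, the first part contributes at most $C\iint(M|\nabla f|^r)^{2/r}\lesssim\|\nabla f\|^2$.

By Jensen's inequality, the second part contributes at most a constant times
$$\iiint|f(x,t)-f(x,s)|^2\sum_\lambda\lambda^{-4}e^{-c|t-s|/2\lambda^2}\,dx\,ds\,dt .$$
The inner sum is $\lesssim|t-s|^{-2}$, so this is $\lesssim\|D_t^{1/2}f\|^2$. ∎

**Lemma 5 (capacity test).** *Let $\sigma\ge0$ be bounded and compactly supported on $\mathbb R^{n+1}$. Suppose that for every $\lambda$ and every $K\in\mathcal K_\lambda$ there is $v\in\mathsf E$ with*
$$\|v\|_{(\lambda)}^2+\lambda^2\iint_K\sigma|1-v|^2\lesssim\kappa(K)|K|.\tag{3.5}$$
*Then $\iint\sigma|f|^2\lesssim\mathcal E_V(f)$ for all $f\in\mathsf E$. The constant depends only on $n$ and the constant in (3.5).*

*Proof.* Take $B=|D_t|-\Delta$. By the spectral theorem,
$$\iint\sigma|f|^2\le\|(B+\sigma)^{1/2}f\|^2\lesssim\sum_\lambda\lambda^{-2}\|P^\sigma_\lambda(1-J^\sigma_\lambda)f\|^2 .$$
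Omitting the index $\lambda$, we have
$$P^\sigma(1-J^\sigma)f=P^\sigma(1-J^\sigma)(1-P^0)f+P^\sigma P^0(1-J^0)f+P^\sigma D^\sigma P^0f .$$
The first two terms contribute $\lesssim\mathcal E(f)$, by the spectral theorem for $B$. The third is bounded pointwise by $P^0D^\sigma P^0|f|$. In view of Lemma 2, it suffices to prove
$$\|P_\lambda^0D_\lambda^\sigma P_\lambda^0g\|\lesssim\|\kappa_\lambda g\|\qquad(0\le g\in L^2).\tag{3.6}$$

Let $\lambda=1$. The kernel of $J^0P^0=\int_0^\infty e^{-s}e^{-(1+s)B}ds$ and its first derivatives are bounded by a multiple of
$$\omega(x,t)=(1+|x|)^{-3n-5}(1+t^2)^{-1}.$$
For $K\in\mathcal K_1$ put $m_K(g)=(\omega*g)(X_K)$. With $z=J^0P^0g$ we get $\|\chi_Kz\|_{C^1}\lesssim m_K(g)$. Take $u=z-\chi_Kzv$ in (3.2), with $v$ from (3.5). By (3.4),
$$(D^{\sigma1_K}P^0g,P^0g)\lesssim\kappa(K)\,m_K(g)^2.$$

On nonnegative functions,
$$D^\sigma=\sum_{K\in\mathcal K_1}J^0\sigma1_KJ^\sigma\le\sum_{K\in\mathcal K_1}D^{\sigma1_K}.$$
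Each $D^{\sigma1_K}$ is positive semidefinite by (3.2). So for $h\ge0$ the Cauchy–Schwarz inequality gives
$$(D^\sigma P^0g,P^0h)\lesssim\sum_K\kappa(K)\,m_K(g)\,m_K(h).$$
Finally, $m_K(g)^2\lesssim m_K(g^2)$. Hence $\sum_Km_K(h)^2\lesssim\|h\|^2$ and, by (3.1), $\sum_K\kappa(K)^2m_K(g)^2\lesssim\|\kappa_1g\|^2$. This proves (3.6). ∎

## 4. Resolvent estimates

Write
$$R_\lambda=(1+\lambda^2\mathcal H)^{-1},\qquad R^0_\lambda=(1+\lambda^2\mathcal H_0)^{-1},\qquad G_\lambda=R_\lambda^0-R_\lambda=\lambda^2R_\lambda\,aV R^0_\lambda .$$
For smooth $\eta$, bounded together with its first derivatives, and $u\in\mathsf E$,
$$\mathcal H(\eta u)=\eta\mathcal Hu+u\,\partial_t\eta-A\nabla u\cdot\nabla\eta-\operatorname{div}(uA\nabla\eta).\tag{4.1}$$

**Lemma 6.** *There is $c_0=c_0(n,\Lambda)\in(0,1)$ such that, if $0<c\le c_0$, $\lambda\le\ell(K)$ and $g,F,h\in L^2$, then*
$$\big\|\rho_K^c\,R_\lambda(g+\lambda\operatorname{div}F+\lambda V^{1/2}h)\big\|_{(\lambda,V)}\lesssim\big\|\rho_K^c(|g|+|F|+|h|)\big\|.$$

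*Proof.* Let $u=R_\lambda(g+\lambda\operatorname{div}F+\lambda V^{1/2}h)$ and $\eta=\rho_K^c$. Then $\lambda|\nabla\eta|+\lambda^2|\partial_t\eta|\le2c\eta$. By (4.1) and (2.2),
$$\|\eta u\|_{(\lambda,V)}\le C\|\eta(|g|+|F|+|h|)\|+Cc\,\|\eta u\|_{(\lambda)} .$$
For small $c$ the last term can be absorbed. ∎

Let $\mathsf X$ be the Fréchet space of all $g$ with $\rho_K^cg\in L^2$ for every $c>0$. It does not depend on $K$, contains $L^\infty$, and contains $L^2$ densely. By Lemma 6, which includes the case $V=0$, the operators $R_\lambda$, $R_\lambda\operatorname{div}$ and $R^0_\lambda$ extend continuously to $\mathsf X$. Lemma 6 and the resolvent identities persist.

If $\Phi=\Phi(x)$ is bounded and $\nabla\Phi\in\mathsf X$, then
$$\Phi=R_\lambda\big(\Phi+\lambda^2aV\Phi-\lambda^2\operatorname{div}A\nabla\Phi\big).\tag{4.2}$$
To see this, multiply $\Phi$ by expanding cutoffs and pass to the limit in $\mathsf X$. In particular $R^0_\lambda1=1$, and
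$$w_\lambda:=1-R_\lambda1=G_\lambda1=R_\lambda(\lambda^2aV).$$

**Lemma 7.** *For $K\in\mathcal K_\lambda$ and $0<c\le c_0$, one has $\|\rho_K^cw_\lambda\|_{(\lambda)}^2\lesssim_c\kappa(K)|K|$.*

*Proof.* Take a smooth partition of unity $(\zeta_Q)_{\ell(Q)=\lambda}$ with $\operatorname{supp}\zeta_Q\subset3Q$ and $|\nabla\zeta_Q|\lesssim\lambda^{-1}$. Put $\Phi=\sum\zeta_Q\phi_Q$, so that $1-\Phi=\sum\zeta_Q(1-\phi_Q)$. Bounded overlap and (3.1) give
$$\iint\rho_K^{2c}\big(\Phi^2+\lambda^2|\nabla\Phi|^2+\lambda^2V(1-\Phi)^2\big)\lesssim_c\kappa(K)|K|.$$
Since $\Phi$ does not depend on $t$, this controls $\|\rho_K^c\Phi\|^2_{(\lambda)}$. By (4.2),
$$w_\lambda-\Phi=R_\lambda\big(\lambda^2aV(1-\Phi)-\Phi+\lambda^2\operatorname{div}A\nabla\Phi\big),$$
and Lemma 6 finishes the proof. ∎

The next lemma converts higher integrability into a power of capacity.

**Lemma 8.** *There is $\varepsilon=\varepsilon(n,\Lambda)\in(0,1)$ such that, for $K\in\mathcal K_\lambda$ and $g\in\mathsf X$,*
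$$\iint_K|G_\lambda g|^2\lesssim\kappa(K)^\varepsilon\iint\rho_K^{c_0/4}|g|^2 .$$

*Proof.* Let $\lambda=1$. First suppose that $\|g\|=1$ and that $g$ is supported in $Q\times\mathbb R$, where $\ell(Q)=1$. Put $z=R_1^0g$. For any $z_1\in\mathsf E$,
$$G_1g=z_1-R_1(1+\mathcal H_0)z_1+R_1\big(aV(z-z_1)\big).$$
Hence (2.2) gives
$$\|G_1g\|\lesssim\|z_1\|_{(1)}+\|V^{1/2}(z-z_1)\|.\tag{4.3}$$

Fix $j\ge0$, and let $Q^*=Q^{(j)}$ and $\phi=\phi_{Q^*}$. Then $\int\phi^2\le2^{j(n+2)}\kappa(Q)$ and
$$-\Delta\phi+4^{-j}\phi=1_{3Q^*}V(1-\phi).$$
As in Moser's estimates for supersolutions, test this equation with $|y|^2\phi_\theta^{-1/2}$, where $y\in C_c^\infty(\mathbb R^n)$, $\phi_\theta=\phi+\theta$ and $0<\theta<1$. We obtain
$$\int_{3Q^*}V(1-\phi)\phi_\theta^{-1/2}|y|^2+\frac12\int\phi_\theta^{-3/2}|\nabla\phi|^2|y|^2\le2\int\phi_\theta^{-1/2}|y||\nabla y||\nabla\phi|+\int\phi^{1/2}|y|^2 .$$
Apply Young's inequality, use $0\le\phi\le1$, and let $\theta\to0$. This yields
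$$\int\big(|\nabla\phi|^2+1_{3Q^*}V(1-\phi)^2\big)|y|^2\lesssim\int\phi^{1/2}\big(|y|^2+|\nabla y|^2\big).\tag{4.4}$$
By density and Fatou's lemma, (4.4) holds for all $y\in H^1(\mathbb R^n)$.

Choose a cutoff $\chi=\chi(x)$ equal to $1$ on $Q^*$, supported in $3Q^*$, with $|\nabla\chi|\lesssim2^{-j}$. Since $(1-\chi)g=0$, (4.1) and (2.2) for $\mathcal H_0$ give $\|(1-\chi)z\|_{(1)}\lesssim2^{-j}$.

Now take $z_1=(1-\chi)z+\phi\chi z$, so that $z-z_1=(1-\phi)\chi z$. Multiplication by $\phi\chi$ commutes with $D_t^{1/2}$. Use (4.3), then (4.4) with $y=\chi z(\cdot,t)$, and then Hölder's inequality and (2.3). With $q=p/(p-2)\ge4$, we get
$$\|G_1g\|^2\lesssim4^{-j}+\iint\phi^{1/2}\big(|z|^2+|\nabla z|^2+|D_t^{1/2}z|^2\big)\lesssim4^{-j}+\big(2^{j(n+2)}\kappa(Q)\big)^{1/q}.$$
Choose $2^j\approx\kappa(Q)^{-1/(2n+4)}$, or let $j\to\infty$ if $\kappa(Q)=0$. This gives $\|G_1g\|\lesssim\kappa(Q)^\varepsilon$ for some $\varepsilon\in(0,1)$.

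For $K,K'\in\mathcal K_1$, this bound, Lemma 6 and (3.1) give
$$\|1_KG_11_{K'}\|_{2\to2}\lesssim\min\{\kappa(K')^\varepsilon,\rho_K(X_{K'})^{c_0}\}\lesssim\kappa(K)^{\varepsilon/2}\rho_K(X_{K'})^{c_0/4}.$$
Sum over $K'$ and apply the Cauchy–Schwarz inequality. ∎

## 5. The square function estimate for bounded potentials

**Proposition 9.** *For $f\in\mathsf E$, one has $S_{\mathcal H}(f)\le C(n,\Lambda)\,\mathcal E_V(f)$.*

*Proof.* **Step 1: cubes that are not thin.** If $K\in\mathcal K_\lambda$ is not thin, then $\kappa(K)>\delta_0$, and Lemma 6 gives
$$\iint_K|f-R_\lambda f|^2\lesssim\kappa(K)^2\iint\rho_K^{2c_0}|f|^2.$$
By (3.1), $\sum_{K\in\mathcal K_\lambda}\kappa(K)^2\rho_K^{2c_0}\lesssim\kappa_\lambda^2$. These cubes therefore contribute at most $C\iint W|f|^2$ to $S_{\mathcal H}(f)$. This is $\lesssim\mathcal E_V(f)$ by Lemma 2.

**Step 2: the principal part.** For $g\in\mathsf X$ define
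$$U_\lambda g=\sum_{K\in\mathcal K_\lambda\text{ thin}}1_K\,(g-R_\lambda g-g_Kw_\lambda).$$
Then $U_\lambda1=0$. On a thin cube $K\in\mathcal K_\lambda$ we have $U_\lambda g=(g-R^0_\lambda g)+G_\lambda(g-g_K)$. So (Q2) and Lemmas 8 and 4 give
$$\sum_\lambda\lambda^{-2}\|U_\lambda g\|^2\lesssim\mathcal E(g)\qquad(g\in\mathsf E).\tag{5.1}$$
It is essential below that $V$ does not occur on the right.

For thin $K\in\mathcal K_\lambda$ put $s_K=\lambda^{-2}|K|^{-1}\iint_K|w_\lambda|^2$. By Lemma 7,
$$s_K\lesssim\ell(K)^{-2}\kappa(K).\tag{5.2}$$
By (5.1), it remains to bound $\sum_{K\text{ thin}}s_K|K||f_K|^2$. Let $\sigma=\sum s_K1_K$, summed over any finite family of thin cubes. By Jensen's inequality and Lemma 5, it suffices to verify (3.5) for $\sigma$, uniformly in the family.

**Step 3: the $T(b)$ argument.** Fix any parabolic cube $K_0=Q_0\times I_0$ and normalize $\ell(K_0)=1$. Put
$$w=w_1,\qquad b=1-w=R_11,\qquad v=\chi_{K_0}w.$$
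Lemma 7 and (3.4) give $\|v\|_{(1)}^2\lesssim\kappa(K_0)$.

The identity $(1-R_\lambda)R_1=\lambda^2R_\lambda(1-R_1)$ gives $b-R_\lambda b=\lambda^2R_\lambda w$. Also $U_\lambda b=-U_\lambda w$. Hence, on a thin cube $K\subset K_0$ of side $\lambda$,
$$(1-v_K)\,w_\lambda=\lambda^2R_\lambda w+U_\lambda v-R_\lambda(w-v).\tag{5.3}$$
Lemmas 6 and 7 give $\iint_{K_0}|R_\lambda w|^2\lesssim\kappa(K_0)$ for $\lambda\le1$.

Outside $3Q_0\times3I_0$ we have $\rho_K\le\rho_{K_0}^{c_1/\lambda}$ for all $K\in\mathcal K_\lambda$ contained in $K_0$, where $c_1=c_1(n)\in(0,1)$. There are $\lambda^{-n-2}$ such cubes, and $\rho_{K_0}\le e^{-1}$. So the sum of their weights $\rho_K^{2c_0}$ is $\lesssim\lambda^4\rho_{K_0}^{c_0c_1}$ on that region. Since $w-v$ vanishes on $3Q_0\times3I_0$, Lemmas 6 and 7 give
$$\iint_{K_0}|R_\lambda(w-v)|^2\lesssim\lambda^4\kappa(K_0).$$
Square (5.3), integrate over $K$, multiply by $\lambda^{-2}$ and sum. Using (5.1) for $v$, we obtain
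$$\sum_{K\subset K_0\text{ thin}}s_K|K||1-v_K|^2\lesssim\mathcal E(v)+\sum_{\lambda\le1}\lambda^2\kappa(K_0)\lesssim\kappa(K_0).$$
By (5.2) and Lemma 4, we also have
$$\sum_{K\text{ thin}}s_K\iint_K|v-v_K|^2\lesssim\mathcal E(v)\lesssim\kappa(K_0).$$
Finally, by (5.2) and (3.1), the thin cubes strictly containing $K_0$ satisfy $\sum s_K\lesssim\sum_j4^{-j}3^j\kappa(K_0)\lesssim\kappa(K_0)$, while $\iint_{K_0}|1-v|^2\lesssim1$.

Together these bounds give $\iint_{K_0}\sigma|1-v|^2\lesssim\kappa(K_0)$, which proves (3.5). ∎

## 6. Open sets

### Proof of Theorem A and Corollary B

First, $C_c^\infty(\Omega)$ is dense in $\mathsf F$. Indeed, let $0\le u\in\mathsf F$ and take real $\varphi_k\in C_c^\infty(\Omega)$ converging to $u$ in $H^1$. The functions $\min(u,\varphi_k^+)$ are bounded, compactly supported in $\Omega$, and converge to $u$ in $\mathsf F$. They can then be mollified. Regularizing in time shows that $C_c^\infty(\Omega\times\mathbb R)$ is dense in $\mathsf E(\mathsf F)$.

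Extend $A$, $a$ and $V$ outside $\Omega$ by $I$, $1$ and $0$. Choose $\zeta_j\in C_c^\infty(\Omega;[0,1])$ such that, on each compact subset of $\Omega$, $\zeta_j=1$ for large $j$. Define the bounded potentials
$$V_j=\min(V,j)+|\nabla\zeta_j|^2+j(1-\zeta_j)^2,$$
and let $\mathcal H_j$ be the corresponding operators on $\mathbb R^{n+1}$.

Fix $f\in C_c^\infty(\Omega\times\mathbb R)$ and $\lambda$, and let $u_j=(1+\lambda^2\mathcal H_j)^{-1}f$. By (2.2), $\|u_j\|_{(\lambda,V_j)}\lesssim\|f\|$. Let $u$ be a weak limit point of $(u_j)$ in $\mathsf E$.

The functions $\zeta_ju_j$ are bounded in $L^2(\mathbb R;H^1_0(\Omega))$, and $(1-\zeta_j)u_j\to0$ in $L^2$. Moreover $\|\min(V,m)^{1/2}u\|$ is bounded uniformly in $m$. Thus $u$ vanishes outside $\Omega\times\mathbb R$ and belongs to $\mathsf E(\mathsf F)$.

In $L^2$ of compact subsets of $\Omega\times\mathbb R$ we have $V_j^{1/2}\to V^{1/2}$ strongly, and hence $V_j^{1/2}u_j\rightharpoonup V^{1/2}u$ along the subsequence. We may therefore pass to the limit in the equation tested against $C_c^\infty(\Omega\times\mathbb R)$. This gives $u=(1+\lambda^2\mathcal H)^{-1}f$, so the whole sequence converges weakly.

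Weak lower semicontinuity, Fatou's lemma and Proposition 9 now give
$$S_{\mathcal H}(f)\le\liminf_jS_{\mathcal H_j}(f)\lesssim\lim_j\mathcal E_{V_j}(f)=\mathcal E_V(f).$$
Lemma 1 completes the proof. ∎

### Proof of Theorem C

Cover $N$ by finitely many bounded open sets $O_i$, $i\ge1$, in each of which $\Omega$ agrees with the region above a Lipschitz graph. Put $O_0=\mathbb R^n\setminus N$. Let $\mathsf F_i$ be the $H^1$-closure of the restrictions of $C_c^\infty(O_i\setminus\Gamma)$ to $\Omega\cap O_i$. Extension by zero embeds $\mathsf F_i$ in $\mathsf F$. Let $\mathcal H^i$ be the parabolic operator with form domain $\mathsf F_i$. We claim that
$$S_{\mathcal H^i}(g)\lesssim\mathcal E(g)\qquad(g\in\mathsf E(\mathsf F_i)).\tag{6.1}$$

For $i=0$ this is Theorem A, because $\mathsf F_0=H^1_0(\Omega)$.

For $i\ge1$, flatten the graph $x_n=\varphi(x')$ by the map $(x',x_n)\mapsto(x',x_n-\varphi(x'))$. It is bi-Lipschitz and preserves measure, so it preserves our class of operators. The image of $(O_i\setminus\Gamma)\cap\overline\Omega$, together with its mirror image in $\{x_n=0\}$, is an open set $\tilde O_i$. Even reflection identifies $\mathsf F_i$ with the even part of $H^1_0(\tilde O_i)$, as one sees on compactly supported Lipschitz functions. Extend the coefficients so that the operator commutes with the reflection. Theorem A on $\tilde O_i$ then gives (6.1).

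Take a smooth partition of unity $(\eta_i)$ subordinate to $(O_i)$. Take smooth cutoffs $\tilde\eta_i$ supported in $O_i$ and equal to $1$ near $\operatorname{supp}\eta_i$. Since $N$ is compact, all of these can be chosen with bounded gradients. They multiply $\mathsf F$ into $\mathsf F_i$.

For $f\in\mathsf E(\mathsf F)$ let $g=\eta_if$ and $u=(1+\lambda^2\mathcal H^i)^{-1}g$. By (2.2), $\|u-g\|_{(\lambda)}\lesssim\lambda\,\mathcal E(g)^{1/2}$. Since $g$ vanishes near $\operatorname{supp}\nabla\tilde\eta_i$, the weak form of (4.1) gives
$$(1+\lambda^2\mathcal H)(\tilde\eta_iu)=g-\lambda^2A\nabla(u-g)\cdot\nabla\tilde\eta_i-\lambda^2\operatorname{div}\big((u-g)A\nabla\tilde\eta_i\big)$$
in $\mathsf E(\mathsf F)^*$. Applying (2.2) again,
$$\|g-(1+\lambda^2\mathcal H)^{-1}g\|\le\|g-u\|+C\lambda^2\mathcal E(g)^{1/2}.$$
Use this and (6.1) for $\lambda\le1$, and contractivity of the resolvent for $\lambda>1$. Summing over $i$ gives $S_{\mathcal H}(f)\lesssim\mathcal E(f)+\|f\|^2$, and Lemma 1 applies. ∎

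## 7. Proof of Theorem D

We transplant McIntosh's abstract counterexample [Mc1] first to a graph and then to a domain. The first step uses linear functions on Gauss space, an idea familiar from Ornstein–Uhlenbeck theory [MvN]. The second uses rooms and passages, in the spirit of [CdV].

Let $\mathfrak a$ be a closed sectorial form with operator $T$. Call a vector $f$ in the form domain **$M$-bad** if $S_T(f)>M\operatorname{Re}\mathfrak a(f,f)$. This property is unchanged if $\mathfrak a$ is multiplied by a power of $4$, or if $\mathfrak a$ and the inner product are multiplied by the same positive constant.

**Transfer principle.** Let $\mathfrak a$ be a sectorial form on a finite-dimensional Hilbert space. Let $j_\epsilon$ be linear maps from that space into the domains of closed sectorial forms $\mathfrak a_\epsilon$. Suppose that for each $f$, as $\epsilon\to0$,
$$\|j_\epsilon f\|\to\|f\|,\qquad|\mathfrak a_\epsilon(j_\epsilon f,g)-(j_\epsilon Tf,g)|\le o(1)\big(\|g\|^2+\operatorname{Re}\mathfrak a_\epsilon(g,g)\big)^{1/2},\tag{7.1}$$
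uniformly in $g$. *If $f$ is $M$-bad, then so is $j_\epsilon f$ for small $\epsilon$.*

Indeed, put $u=(1+\lambda^2T)^{-1}f$ and $g=(1+\lambda^2T_\epsilon)^{-1}j_\epsilon f-j_\epsilon u$. Then
$$\|g\|^2+\lambda^2\mathfrak a_\epsilon(g,g)=\lambda^2\big((j_\epsilon Tu,g)-\mathfrak a_\epsilon(j_\epsilon u,g)\big),$$
so $\|g\|\to0$. Thus each term of $S_{T_\epsilon}(j_\epsilon f)$ converges to the corresponding term of $S_T(f)$. Taking $g=j_\epsilon f$ in (7.1) and using polarization gives $\mathfrak a_\epsilon(j_\epsilon f,j_\epsilon f)\to\mathfrak a(f,f)$. This proves the principle.

**Step 1: matrices.** By [Mc1] there is a closed sectorial form $\mathfrak a$ with $\operatorname{dom}\sqrt T\ne\operatorname{dom}\sqrt{T^*}$. After adding $1$ to $T$ we may assume it is coercive. Let $|\operatorname{Im}\mathfrak a|\le\Lambda_0\operatorname{Re}\mathfrak a$ on the diagonal.

If both domains contained the form domain, the closed graph theorem and the duality argument of Lemma 1 would show that both equal it. So, passing to the adjoint if necessary, some $f$ in the form domain has $S_T(f)=\infty$.

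Given $M$, restrict $\mathfrak a$ to the span of $f$ and a sufficiently large finite set of the vectors $(1+\lambda^2T)^{-1}f$. The restriction leaves these resolvent vectors unchanged, so $f$ is $M$-bad for it. In a suitable basis of this space $\mathbb C^m$,
$$\mathfrak a(\xi,\xi')=\sum_{j=1}^m(1+i\beta_j)\xi_j\overline{\xi'_j},\qquad(\xi,\xi')=C\xi\cdot\overline{\xi'},\qquad\beta_j\in[-\Lambda_0,\Lambda_0],$$
with $C$ Hermitian and positive definite.

We may assume that $C$ is real. To arrange this, take the direct sum with the data $(\bar C,\beta)$ and apply the unitary map $(\xi,\xi')\mapsto2^{-1/2}(\xi+\xi',i\xi-i\xi')$. The operator is $T=C^{-1}\operatorname{diag}(1+i\beta_j)$.

**Step 2: graphs.** Let $\gamma$ be the centred Gaussian density on $\mathbb R^m$ with covariance $C$. Consider the nearest-neighbour graph on $\{y\in\epsilon\mathbb Z^m:|y|_\infty\le1/\epsilon\}$. Give the vertex $y$ the mass $\mu_y=\epsilon^m\gamma(y)$. For the edge $e=\{y,y+\epsilon e_j\}$ set
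$$c_e=\epsilon^{m-2}\gamma(y+\epsilon e_j/2),\qquad\beta_e=\beta_j.$$
On $\ell^2(\mu)$ define
$$\mathfrak a_\epsilon(F,G)=\sum_{e=\{y,y'\}}(1+i\beta_e)c_e\,(F(y')-F(y))\overline{(G(y')-G(y))},\tag{7.2}$$
and let $j_\epsilon\xi(y)=\xi\cdot y$. Riemann sums give $\|j_\epsilon\xi\|^2\to C\xi\cdot\bar\xi$. At interior vertices,
$$T_\epsilon j_\epsilon\xi(y)=\sum_j(1+i\beta_j)\xi_j\,\frac{\gamma(y-\epsilon e_j/2)-\gamma(y+\epsilon e_j/2)}{\epsilon\gamma(y)}=j_\epsilon T\xi(y)+O\big(\epsilon(1+|y|)^2\big).$$
At boundary vertices both $T_\epsilon j_\epsilon\xi$ and $j_\epsilon T\xi$ are $O(1/\epsilon)$, and these vertices have total mass $O(e^{-c/\epsilon^2})$. So (7.1) holds.

Fix a finite connected graph of this kind with an $M$-bad vector, and now write $T$ for its operator.

**Step 3: rooms and passages.** Place the vertices in general position in $\{x_3>1\}\subset\mathbb R^3$. Multiply all $\mu_y$ and $c_e$ by one small constant. We can then assume that the balls $B_y$ of volume $\mu_y$ centred at the vertices have disjoint closures in $\{x_3>0\}$, and that each straight edge meets only the closed balls at its endpoints.

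Let $\epsilon\in2^{-\mathbb N}$ be a new small parameter. For $e=\{y,y'\}$, join the two centres by an open circular cylinder $Z_e$ of cross-sectional area $\epsilon^2c_e\operatorname{dist}(B_y,B_{y'})$. Let $Z'_e$ be its middle part, between the two planes orthogonal to its axis and tangent to the balls. From the centre of a ball reaching lowest, drop a vertical tube of radius $\epsilon^2$ to $\{x_3=0\}$. Let $O_\epsilon$ be the union of the balls, the cylinders and the tube. Set $\beta=\beta_e$ on $Z'_e$ and $\beta=0$ elsewhere in $O_\epsilon$.

Let $\Omega$ be *any* open set such that $O_\epsilon$ is a component of $\Omega\cap\{x_3>0\}$. Extend $\beta$ to $\Omega$ measurably, with values in $[-\Lambda_0,\Lambda_0]$. On $H^1(\Omega)$ put
$$\mathfrak a_\epsilon(u,g)=\epsilon^{-2}\int_\Omega(1+i\beta)\nabla u\cdot\overline{\nabla g}.$$
For a function $F$ on the graph, let $j_\epsilon F\in H^1(\Omega)$ be the continuous function which:

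- equals $F(y)$ on $B_y$ and on the adjoining ends of the cylinders and the tube, up to the tangent planes;
- is affine along each $Z_e'$;
- decreases affinely to $0$ along the rest of the tube, and vanishes outside $O_\epsilon$.

Clearly $\|j_\epsilon F\|\to\|F\|$. For $g\in H^1(\Omega)$, let $g_{e,y}$ be its mean over the end disc of $Z'_e$ at $B_y$. Integration along the axes gives
$$\mathfrak a_\epsilon(j_\epsilon F,g)=\sum_{e=\{y,y'\}}(1+i\beta_e)c_e(F(y')-F(y))\overline{(g_{e,y'}-g_{e,y})}+O(\|\nabla g\|),$$
where the error comes from the vertical tube.

Let $Y\subset B_y$ be the part of $Z_e$ at axial distance between $\epsilon$ and $2\epsilon$ from that disc, on the side of $y$. Then $|Y|\approx\epsilon^3$. Integration along the axis and Sobolev's inequality in $B_y$ give
$$|g_{e,y}-g_Y|\lesssim\epsilon^{-1/2}\|\nabla g\|,\qquad|g_Y-g_{B_y}|\le|Y|^{-1/6}\|g-g_{B_y}\|_{L^6(B_y)}\lesssim\epsilon^{-1/2}\|\nabla g\|.$$
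If each $g_{e,y}$ is replaced by $g_{B_y}$, the sum above becomes $\sum_y\mu_y\,TF(y)\,\overline{g_{B_y}}$, by (7.2). This differs from $(j_\epsilon TF,g)$ by $O(\epsilon\|g\|)$. Since $\|\nabla g\|=\epsilon(\operatorname{Re}\mathfrak a_\epsilon(g,g))^{1/2}$, (7.1) holds with error $O(\epsilon^{1/2})$, uniformly in $\Omega$.

So for each $M\in\mathbb N$ we obtain a bounded set $O^M$, a coefficient on it, and a nonconstant function $f_M$ vanishing outside $O^M$. This function is $M$-bad for the Neumann form of every admissible $\Omega$.

**Step 4: gluing.** Shrink each $O^M$ by a dyadic factor, which preserves badness, until $\|f_M\|\le\|\nabla f_M\|$. Shrinking further and translating horizontally, place the sets $O^M$ in $(0,1)^3$ with pairwise disjoint closures. Let $\Omega$ be the union of these sets, the open base discs of their tubes, and the box $(0,1)^2\times(-1,0)$. Put $\beta=0$ on the box.

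Then $\Omega$ is open, bounded and connected, $|\beta|\le\Lambda_0$, and
$$S_L(f_M)>\tfrac M2\|f_M\|_{H^1(\Omega)}^2\qquad\text{for every }M.$$
By (Q1) and the closed graph theorem, $H^1(\Omega)\not\subset\operatorname{dom}\sqrt L$. ∎

## References

- **[AEN]** P. Auscher, M. Egert, K. Nyström, *$L^2$ well-posedness of boundary value problems for parabolic systems with measurable coefficients*, J. Eur. Math. Soc. 22 (2020); arXiv:1607.06246.
- **[AHLMT]** P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, Ph. Tchamitchian, *The solution of the Kato square root problem for second order elliptic operators on $\mathbb R^n$*, Ann. of Math. 156 (2002).
- **[AKM]** A. Axelsson, S. Keith, A. McIntosh, *The Kato square root problem for mixed boundary value problems*, J. London Math. Soc. 74 (2006).
- **[AT]** P. Auscher, Ph. Tchamitchian, *Square roots of elliptic second order divergence operators on strongly Lipschitz domains: $L^2$ theory*, J. Anal. Math. 90 (2003).
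- **[AtEN]** A. Ataei, M. Egert, K. Nyström, *The Kato square root problem for weighted parabolic operators*, Anal. PDE 18 (2025).
- **[Ba]** J. Bailey, *The Kato square root problem for divergence form operators with potential*, arXiv:1812.10196.
- **[BEH]** S. Bechtel, M. Egert, R. Haller-Dintelmann, *The Kato square root problem on locally uniform domains*, Adv. Math. 375 (2020); arXiv:1902.03957.
- **[BHSTW]** S. Bechtel, C. Hutcheson, T. Schmatzler, T. Tasci, M. Wittig, *A second order approach to the Kato square root problem on open sets*, arXiv:2406.12812.
- **[BO]** J. Bailey, E. M. Ouhabaz, *The Kato square root problem on an arbitrary domain of $\mathbb R^d$*, arXiv:1902.01101.
- **[CdV]** Y. Colin de Verdière, *Construction de laplaciens dont une partie finie du spectre est donnée*, Ann. Sci. École Norm. Sup. 20 (1987).
- **[EHT]** M. Egert, R. Haller-Dintelmann, P. Tolksdorf, *The Kato square root problem for mixed boundary conditions*, J. Funct. Anal. 267 (2014).
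- **[GHN]** F. Gesztesy, S. Hofmann, R. Nichols, *On stability of square root domains for non-self-adjoint operators under additive perturbations*, arXiv:1212.5661.
- **[Ha]** M. Haase, *The Functional Calculus for Sectorial Operators*, Birkhäuser, 2006.
- **[Ka]** T. Kato, *Fractional powers of dissipative operators*, J. Math. Soc. Japan 13 (1961).
- **[Kap]** S. Kaplan, *Abstract boundary value problems for linear parabolic equations*, Ann. Scuola Norm. Sup. Pisa 20 (1966).
- **[Li]** J.-L. Lions, *Espaces d'interpolation et domaines de puissances fractionnaires d'opérateurs*, J. Math. Soc. Japan 14 (1962).
- **[Mc1]** A. McIntosh, *On the comparability of $A^{1/2}$ and $A^{*1/2}$*, Proc. Amer. Math. Soc. 32 (1972).
- **[Mc2]** A. McIntosh, *Operators which have an $H_\infty$ functional calculus*, Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986).
- **[MvN]** J. Maas, J. van Neerven, *Boundedness of Riesz transforms for elliptic operators on abstract Wiener spaces*, J. Funct. Anal. 257 (2009).
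- **[Ny]** K. Nyström, *The kinetic Kato square root problem*, arXiv:2611.03104.
- **[Ou]** E. M. Ouhabaz, *The square root of a parabolic operator*, arXiv:2006.10326.
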